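\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\title[Pseudo-rotations with extra periodic orbits]{Pseudo-rotations with extra periodic orbits: dimension four, convex hypersurfaces and Finsler spheres}
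\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $C^\infty$ Hamiltonian diffeomorphisms of $\C P^2$ with any finite number $N\geq 3$ of periodic points, $C^\infty$ strictly convex hypersurfaces in $\R^6$ with any finite number $N\geq 3$ of closed characteristics, and $C^\infty$ Finsler metrics on $S^3$ with any finite number $N\geq 4$ of closed geodesics. The analogous statements hold in all higher dimensions. Thus each of the classical ``two or infinitely many'' theorems fails to generalize already in the next dimension.

We also show that the phenomenon depends on arithmetic. Our diffeomorphisms are Anosov--Katok pseudo-rotations with a quadratic irrational angle, whereas an exponentially Liouville one always has exactly $\chi(M)$ periodic points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed and connected symplectic manifold. Following Joksimovi\'c and Seyfaddini \cite{JS}, we call $\varphi\in\Ham(M,\omega)$ a {\bf pseudo-rotation} if its set of periodic points is finite. It is an {\bf Anosov--Katok pseudo-rotation} (AKPR) if, in addition, it is a $C^\infty$ limit of symplectic conjugates of elements of a Hamiltonian torus action. Everything in this paper is $C^\infty$ unless stated otherwise.

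The most basic question about a pseudo-rotation is how many periodic points it has. On $S^2$ the answer is two, by a theorem of Franks \cite{Fr92,Fr96}. This led Hofer and Zehnder \cite[p.~263]{HZ} to conjecture that any fixed point beyond those required by the Arnold conjecture forces infinitely many periodic points. For $\C P^n$ the prediction, recalled in \cite{JS}, is that every pseudo-rotation has exactly $n+1$ periodic points. Shelukhin \cite{Sh} proved the version in which a fixed point is weighted by the rank of its local Floer homology; see \cite{AL,BX} for further manifolds. He points out that fixed points with trivial local homology escape this approach, although Franks' theorem covers them.

We show that such points, in any finite number and with any periods, occur as soon as $\dim M\geq4$. They also occur for convex Hamiltonian systems and for Finsler geodesic flows. On the other hand, they cannot occur under the Liouville condition of \cite{JS}.

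\subsection{Extra periodic orbits}
Recall that $\varphi$ is \emph{$C^0$ rigid} if $\varphi^{n_i}\to\Id$ uniformly for some sequence $n_i\to\infty$.

\begin{theorem}\label{theo:main}
Suppose that $\dim M\geq4$ and that $M$ carries an effective Hamiltonian circle action $R$ with isolated fixed points. Let $p_1,\dots,p_j$ be positive integers, $j\geq1$. There exist a quadratic irrational $\alpha$ and $\varphi\in\Ham(M,\omega)$ such that:
\begin{enumerate}
\item the periodic orbits of $\varphi$ are the fixed points of the action and exactly $j$ further orbits, of minimal periods $p_1,\dots,p_j$;
\item $\varphi$ is a $C^\infty$ limit of symplectic conjugates of $R_\alpha$, and so is an AKPR;
\item $\varphi$ is not $C^0$ rigid.
\end{enumerate}
In particular, for all $n\geq2$ and $N\geq n+1$, some Hamiltonian diffeomorphism of $\C P^n$ has exactly $N$ periodic points.
\end{theorem}

\begin{remarks}
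Let us comment on the statement.
\begin{itemize}
\item Both bounds are optimal: $n\geq2$ by Franks' theorem, and $N\geq n+1$ by Fortune's \cite{Fo}.
\item The extra orbits can be removed by a $C^\infty$-small perturbation. Hence they are degenerate and their local Floer homology vanishes, in agreement with \cite{Sh}.
\item Items (2) and (3) answer negatively the question, raised in \cite{JS}, of whether all AKPRs are $C^0$ rigid. Non-rigid pseudo-rotations of the disc with regularity below $C^2$ were found in \cite{LWY}.
\end{itemize}
\end{remarks}

\subsection{Convex hypersurfaces and Finsler spheres}
The \emph{$m$-or-$\infty$ conjecture} states that a star-shaped hypersurface in $\R^{2m}$ has either exactly $m$ or infinitely many closed characteristics; see \cite{CGG26} for its history and \cite{WHL} for the convex case. It holds in $\R^4$ \cite{HWZ,CHHL}. \c{C}ineli, Ginzburg and G\"urel proved it for non-degenerate dynamically convex hypersurfaces which are centrally symmetric \cite{CGG24} or lie in $\R^6$ \cite{CGG26}. Similarly, a Finsler $S^2$ has two or infinitely many closed geodesics \cite{CHHL}. On $S^d$ the expected finite number is $2\lfloor (d+1)/2\rfloor$, as in Katok's examples \cite{Ka}. Here and below only prime closed orbits are counted.

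\begin{theorem}\label{theo:contact}
Let $(Y,\lambda)$ be a closed and connected contact manifold of dimension at least $5$. Suppose that a torus $\T^k$, $k\geq3$, acts effectively on $Y$, preserves $\lambda$, contains the Reeb flow, and has a finite number $N_0$ of one-dimensional orbits. Then for every $N\geq N_0$ there are $C^\infty$ functions $f$, arbitrarily $C^3$-close to $1$, such that $f\lambda$ has exactly $N$ closed Reeb orbits.
\end{theorem}

\begin{corollary}\label{cor:convex}
Let $m\geq3$ and $d\geq3$.
\begin{enumerate}
\item For every $N\geq m$ there is a closed $C^\infty$ hypersurface in $\R^{2m}$, with positive definite second fundamental form, which has exactly $N$ closed characteristics.
\item For every $N\geq 2\lfloor (d+1)/2\rfloor$ there is a $C^\infty$ (not necessarily reversible) Finsler metric on $S^d$ with exactly $N$ closed geodesics.
\end{enumerate}
\end{corollary}

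\begin{proof}
For (1), apply Theorem \ref{theo:contact} to the standard action of $\T^m$ on the unit sphere. For (2), let $Y$ be the unit cotangent bundle of the round $S^d$. A maximal torus of $SO(d+1)$ and the geodesic flow generate a torus of dimension $\lfloor (d+1)/2\rfloor+1\geq3$. Its one-dimensional orbits are the $2\lfloor (d+1)/2\rfloor$ oriented great circles preserved by the maximal torus. In both cases, strict convexity (fibrewise in the second) survives a $C^2$-small perturbation.
\end{proof}

A smooth strictly convex hypersurface in $\R^{2m}$ has at least $m$ closed characteristics \cite{CGG24}, so (1) determines all the numbers which occur. Since the extra orbits are degenerate, the corollary also disproves the conjectures that all closed characteristics, or all closed geodesics, are irrationally elliptic when there are finitely many of them; see \cite{WHL,DL}.

\subsection{Exponentially Liouville pseudo-rotations}
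Let $\gamma$ be the spectral norm. As in \cite{JS}, $\varphi$ is \emph{super-exponentially $\gamma$ rigid} if, for each $c>0$, we have $\gamma(\varphi^q)<e^{-cq}$ for infinitely many $q>0$. It is shown there that exponentially Liouville AKPRs have this property and that it implies $C^0$ rigidity, extending \cite{Br2,GG}. It implies considerably more.

\begin{theorem}\label{theo:liouville}
Let $\varphi\in\Ham(M,\omega)$ be super-exponentially $\gamma$ rigid. Then $\varphi$ is a $C^\infty$ limit of Hamiltonian diffeomorphisms of finite order, and every isolated fixed point of $\varphi$ is non-degenerate. If $\varphi$ is a pseudo-rotation, then it has exactly $\chi(M)$ periodic points, all of them fixed.
\end{theorem}

The first assertion should be compared with Bramham's $C^0$ approximation of pseudo-rotations of the disc by periodic maps \cite{Br1}. Theorems \ref{theo:main} and \ref{theo:liouville} leave the following open.

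\begin{question}
For which irrational $\alpha$ does the conclusion of Theorem \ref{theo:main} hold?
\end{question}

\subsection{The method}
In a linear flow with irrational slope we insert one half of a Hamiltonian plug of Wilson type; compare \cite{Wi,Gi} and the trapped Reeb orbits of \cite{GRZ}. This creates one closed orbit, and nearby trajectories are delayed by an unbounded amount. In a true plug a mirror image cancels the delay, but the mirror orbit runs backwards in time, which is impossible for a suspension. We cancel the delay instead one scale at a time, along longer and longer towers over the rotation.

The corrections this requires are not small in $C^\infty$. We write each of them as a short product of conjugates of maps which are small. This is related to the distortion arguments of \cite{CF,Av}, and the use of successive conjugations goes back to \cite{AK}. The conjugating maps are not small either. However, they are arranged periodically, so that they can be produced in the same way at a much coarser scale. In the end only finitely many large perturbations are actually performed.

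The factorization is proved in Section \ref{sec:fact} and the plug is treated in Section \ref{sec:plug}. The three theorems are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We write $\T=\R/\Z$, and $\|\cdot\|$ is the distance to $\Z$. In Darboux coordinates the flow $\phi^\tau_F$ of $F$ is given by $\dot x=\partial_yF$, $\dot y=-\partial_xF$, and $\{F,G\}=\partial_xF\cdot\partial_yG-\partial_yF\cdot\partial_xG$. A bijection is \emph{supported in} a set if it is the identity outside that set.

\subsection{The rotation number}
Fix once and for all
$$A=10^{10},\qquad d_0=10^8,\qquad \beta\in(0,1)\ \text{ with }\ \beta^2-A\beta+1=0,\qquad \Lambda=1/\beta.$$
Let $q_i=(\Lambda^i-\beta^i)/(\Lambda-\beta)$. Then $q_0=0$, $q_1=1$ and $q_{i+1}=Aq_i-q_{i-1}$, so consecutive $q_i$ are coprime integers. Moreover $q_i\beta=q_{i-1}+\beta^i$.

An \emph{address} of length $b$ is a sequence of integers $d=(d_1,\dots,d_b)$ with $|d_i|\leq A/10$. We put $\nu(d)=\sum d_iq_i$. Since $q_{i+1}\geq(A-1)q_i$,
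\begin{equation}\label{eq:address}
|\nu(d)|<q_{b+1}/9,\qquad \nu(d)\beta\equiv\textstyle\sum d_i\beta^i \pmod 1 .
\end{equation}
In particular the integers $\nu(d)$ are ordered lexicographically, the last digit being the most significant.

\begin{lemma}\label{lem:dioph}
If $0<|\nu|<q_{b+1}$, then $\|\nu\beta\|>\beta^b/2$.
\end{lemma}

\begin{proof}
For $p\in\Z$, the integer $q_{b+1}(\nu\beta-p)-\nu\beta^{b+1}=\nu q_b-pq_{b+1}$ is not zero. Hence $|\nu\beta-p|\geq 1/q_{b+1}-\beta^{b+1}\geq\beta^b(1-\beta^2-\beta)$.
\end{proof}

\subsection{Towers}
\begin{lemma}\label{lem:tower}
Let $T$ be a bijection and $Z$ a set whose iterates $T^iZ$, $-N\leq i\leq N'$, are pairwise disjoint, where $N,N'\geq0$. Let $g_i$ be bijections supported in $Z$, and let $g$ be a bijection supported outside $\bigcup T^iZ$. Then $Tg\prod_iT^ig_iT^{-i}$ is conjugate to $Tg\,g_{N'}\cdots g_0\cdots g_{-N}$.
\end{lemma}

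\begin{proof}
Write the map as $Tuk=Tku$, where $k$ is the factor on the top floor. It is conjugate to $kTu=T(T^{-1}kT)u$, in which $k$ has moved down one floor. If $k$ is the factor on the bottom floor, the map is conjugate to $Tu(TkT^{-1})$, in which $k$ has moved up one floor. Now repeat.
\end{proof}

We call $Z$ the \emph{base} of the tower, and refer to this operation as \emph{collapsing} the tower.

\subsection{Product formulas}
\begin{lemma}\label{lem:product}
For every $\varrho\geq2$ there is a constant $C_\varrho$ with the following property. Given vector fields $X_1,\dots,X_N$, there is a word $w(u)=\prod_j\exp(c_juX_{i_j})$, with at most $C_\varrho N$ factors and $|c_j|\leq C_\varrho$, which agrees with $\exp(u\sum X_i)$ to order $\varrho$ at $u=0$. There is also such a word in $X_1,X_2$ which agrees with $\exp(u^2[X_1,X_2])$ to order $\varrho$, and in which the coefficients of each of the two fields add up to zero.
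\end{lemma}

\begin{proof}
The first statement is the splitting formula of Suzuki and Yoshida \cite{Su,Yo}. For the second, the free nilpotent Lie group of step $\varrho$ on $X_1,X_2$ is generated by the two one-parameter subgroups. Write $\exp[X_1,X_2]$ as a word in them and apply the automorphism $X_i\mapsto uX_i$. The sums of the coefficients vanish, as one sees in the abelianization.
\end{proof}

\section{A factorization result}\label{sec:fact}

Fix $n\geq2$. Let $\cU=\T\times(-1,1)^{2n-1}$, with Darboux coordinates $(x_1,y_1,\dots,x_n,y_n)$, $x_1\in\T$. Let $\Omega=\T\times(-200,200)^{2n-1}$, with coordinates $(\xi_1,\eta_1,\dots,\xi_n,\eta_n)$. In this section $k$ is a large integer, and the constants $C,C_r$ do not depend on $k$.

\begin{definition}\label{def:layout}
A \emph{layout of order $k$} consists of
\begin{itemize}
\item numbers $s_1$ and $r_i,s_i$ $(2\leq i\leq n)$ in $[\beta^{3k},\beta^{k/20}]$, with $s_1\leq r_is_i$;
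\item a number $c_0$ with $|c_0|\leq\beta^{k/20}$;
\item a possibly empty interval of integers $\cI\subset[k/20,k]$, with $r_2\leq\beta^{i+4}$ for $i\in\cI$.
\end{itemize}
Its \emph{centres} are the numbers $c=c_0+4\sum_{i\in\cI}d_i\beta^i$ with $d_i\in\Z$, $|d_i|\leq d_0$.
\end{definition}

For each centre $c$, define $\iota_c:\Omega\to\cU$ by
$$x_1=\xi_1,\qquad x_2=c+r_2\xi_2,\qquad x_i=r_i\xi_i\ \ (i\geq3),\qquad y_i=s_i\eta_i .$$
These embeddings have disjoint images. For $F\in C^\infty_c(\Omega)$, let $F^\sharp$ be equal to $s_1F\circ\iota_c^{-1}$ on each image and to zero elsewhere. We give $\Omega$ the Poisson structure $\sum\hbar_i\,\partial_{\xi_i}\wedge\partial_{\eta_i}$, where $\hbar_1=1$ and $\hbar_i=s_1/(r_is_i)\leq1$. Then every $\iota_c$ conjugates the flow of $F$ to that of $F^\sharp$.

We call $F$ \emph{admissible} if it is supported in $\T\times[-1,1]^{2n-1}$ and $\int F\,d\eta_1\equiv0$. The same word is used for compactly supported functions on $\cU$, with $y_1$ in place of $\eta_1$. A diffeomorphism of $\cU$ is \emph{$(k,r)$-small} if it is generated by a Hamiltonian in $C^\infty_c([0,1]\times\cU)$ of $C^r$ norm at most $\beta^{k/40}$.

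\begin{proposition}\label{prop:fact}
For each large $k$ there is a set $\cA_k\ni\Id$ of at most $k^C$ diffeomorphisms of $\cU$ with the following properties.
\begin{enumerate}
\item Every $P\in\cA_k$ is a product of at most $k^C$ \emph{letters}. A letter is the time-one map of an admissible function whose $C^r$ norm is at most $k^{C_r}$ for every $r$.
\item Let $\ell_{k,r}(g)$ be the least number of factors $PvP^{-1}$, with $P\in\cA_k$ and $v$ $(k,r)$-small, whose product is $g$. Choose for each $k$ a layout of order $k$ and an admissible $F_k$, such that $\|F_k\|_{C^r}\leq e^{o(k)}$ for every $r$. Then $\ell_{k,r}(\phi^1_{F_k^\sharp})\leq e^{o(k)}$ for every $r$.
\end{enumerate}
\end{proposition}

Note that $F_k^\sharp$ may consist of exponentially many copies of $F_k$, each of exponentially small size.

\subsection{Stretching and folding in the plane}
Let $(X,Y)$ be coordinates on $\R^2$ and $Q=[-1,1]^2$. Choose an odd non-decreasing function $\zeta$, equal to $Y\log\Lambda$ on $[-\Lambda,\Lambda]$ and constant for $Y\geq2\Lambda$. Let $\Gamma$ be the time-one map of $-X\zeta(Y)$. It equals $(\beta X,\Lambda Y)$ on $\{|Y|\leq1\}$ and sends $\{|Y|>1\}$ to $\{|Y|>\Lambda\}$. It does not increase $|X|$, and it moves $Y$ by a bounded amount.

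Put $B_0=[-\beta,\beta]\times[-\Lambda,\Lambda]$ and $Q_d=[4d\beta-\beta,4d\beta+\beta]\times[-1,1]$ for $|d|\leq d_0$. There is an area-preserving diffeomorphism $J$, compactly supported in $(-1,1)\times(-\Lambda,\Lambda)$, such that
\begin{equation}\label{eq:fold}
J(B_0)\cap\{|Y|\leq1\}=\bigcup_dQ_d,\qquad J^{-1}(X,Y)=\pm(X-4d\beta,Y)+(0,\mathrm{const})\ \text{ on }Q_d .
\end{equation}
Indeed, draw a band $B_1$ in this rectangle which is symmetric about the origin and agrees with $B_0$ near $Y=\pm\Lambda$. Let it run through the $Q_d$ alternately upwards and downwards, and meet $\{|Y|\leq1\}$ nowhere else. The $Q_d$ have total area less than $1$, so we can adjust the width of $B_1$ elsewhere to give it area $4$, the area of $B_0$. By symmetry, the two sides of $B_1$ have equal areas. Choose a compactly supported diffeomorphism which sends $B_0$ to $B_1$ and satisfies \eqref{eq:fold}, with constants such that corresponding pieces of the two bands have equal areas. Moser's argument on each piece and on the two sides makes it area-preserving.

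The map $J$ is Hamiltonian. It is a finite product of time-one maps of compactly supported autonomous Hamiltonians, since these generate a normal subgroup on which the Calabi homomorphism is onto, and the kernel of that homomorphism is simple \cite{Ba}.

For $j\geq1$ and $\cJ\subset\{1,\dots,j-1\}$, put $P_{j,\cJ}=P_1\circ\dots\circ P_j$, where $P_i=J\Gamma$ for $i\in\cJ$ and $P_i=\Gamma$ otherwise.

\begin{lemma}\label{lem:plane}
The set $P_{j,\cJ}(Q)$ lies in $\{|X|\leq1,\ |Y|\leq Cj\}$. Its intersection with $\{|Y|\leq1\}$ is the union of the strips $[c-\beta^j,c+\beta^j]\times[-1,1]$, where $c=4\sum_{i\in\cJ}d_i\beta^i$ and $|d_i|\leq d_0$. On each strip,
$$P_{j,\cJ}^{-1}(X,Y)=(\pm\Lambda^j(X-c),\,Y')\quad\text{with }|Y'|\leq\beta .$$
\end{lemma}

\begin{proof}
A point with $|Y|>1$ is sent by $\Gamma$ outside the support of $J$, so it never returns to $\{|Y|\leq1\}$. On points which remain in $Q$, each $P_i$ acts on $X$ by $X\mapsto\beta X$ or by one of the branches $X\mapsto4d\beta\pm\beta X$. Each branch turns a full vertical segment of $Q$ into another one. Since the set of digits is symmetric, the signs do not affect the set of numbers $c$. Finally $|Y'|\leq\beta$ because $P_j=\Gamma$.
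\end{proof}

\subsection{The set $\cA_k$}
Let $l$ be the least integer with $\Lambda^l\geq k^2$, and set $r_1=\beta^{l+2}$. Take $\lceil 2/r_1\rceil$ equally spaced points $t_a\in\T$. Near each of them we use the magnified coordinates
$$(X,Y)=\Lambda^l(x_1-t_a,x_2,\dots,x_n,\,y).$$
For each $a$ and all $j_1,\dots,j_n\leq3k$, consider two kinds of products of maps of the planes $(X_i,Y_i)$:
\begin{itemize}
\item the product of the maps $P_{j_i,\cJ_i}$, where $\cJ_2$ is an interval and the other $\cJ_i$ are empty;
\item the product of the maps $P_{j_i,\emptyset}$, each conjugated by a quarter turn, so that the roles of $X_i$ and $Y_i$ are exchanged.
\end{itemize}
Each is a composition of $O(k)$ time-one maps of Hamiltonians from a fixed finite list. Along the way $Q^n$ stays in a cube of size $O(k)$.

Cut these Hamiltonians off outside that cube, so that in $\cU$ they are supported within $1/10$ of $(t_a,0)$ in every coordinate. Then subtract from each one its translate by $1/2$ in $y_1$, which makes it admissible. Neither change affects the composition on $Q^n$. The resulting compositions and the identity form $\cA_k$. Item (1) of Proposition \ref{prop:fact} holds because $\Lambda^l\leq\Lambda k^2$.

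\subsection{Proof of item (2)}
Fix the sequence of layouts. A \emph{family} is a sequence of sets of functions, indexed by $k$. It is \emph{tame} if, for every $r$, its members have $C^r$ norm at most $e^{o(k)}$, uniformly. It is \emph{negligible} if these norms are $O(e^{-ck})$ for every $c$. A tame family in $C^\infty_c(\Omega)$ is \emph{cheap} if, for every $r$, we have $\ell_{k,r}(\phi^\tau_{F^\sharp})\leq e^{o(k)}$ uniformly over its members $F$ and $|\tau|\leq1$. We must show that $(F_k)$ is cheap.

Passing from $F$ to $F^\sharp$ multiplies $C^r$ norms by at most $\Lambda^{3kr}$. Hence negligible families are cheap.

\begin{claim}\label{cl:closure}
Sums of $e^{o(k)}$ members of a cheap family form a cheap family. So do Poisson brackets of two members.
\end{claim}

\begin{proof}
Fix $r$ and $\varepsilon>0$. Let $F$ be such a sum, $N=\lceil e^{\varepsilon k}\rceil$ and $u=\tau/N$. Let $w$ be the word of Lemma \ref{lem:product} in the flows of the summands, and define $e(u)=w(u)^{-1}\phi^u_F$. Then
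$$\phi^\tau_F=\big(w(u)\,e(u)\big)^N .$$
The map $e(u)$ is the time-one map of a vector field $uZ$, where $Z$ is piecewise constant in time and has all its spatial derivatives bounded by $e^{o(k)}$. For large $k$ we have $|u|\,\|Z\|_{C^1}\leq1$. By Gronwall's inequality, every derivative of $e(u)^{\pm1}$ in $u$ and in space is therefore at most $e^{o(k)}$.

Since $e(u)$ agrees with the identity to order $\varrho$, the vector field generating the isotopy $u\mapsto e(u)$ vanishes to order $\varrho-1$ at $u=0$. Its compactly supported Hamiltonian is obtained by integrating the $\xi_1$-component in $\eta_1$. By Taylor's formula, the isotopy $t\mapsto e(tu)$, $t\in[0,1]$, has a Hamiltonian of $C^r$ norm at most $|u|^\varrho e^{o(k)}$.

If $\varrho$ is large in terms of $r$ and $\varepsilon$, the map of $\cU$ which acts as $e(u)$ in every $\iota_c(\Omega)$ is thus $(k,r)$-small. This gives $\ell_{k,r}(\phi^\tau_{F^\sharp})\leq e^{\varepsilon k+o(k)}$, and $\varepsilon$ is arbitrary.

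For a bracket, use the second word of Lemma \ref{lem:product} with $u=\sqrt{|\tau|/N}$. Signs do not matter, because $\ell_{k,r}(g^{-1})=\ell_{k,r}(g)$.
\end{proof}

Near $t_a$, write $\xi'=((\xi_1-t_a)/r_1,\xi_2,\dots,\xi_n)$. Since $1/r_1\leq k^C$, tameness means the same in $\xi$ and in $\xi'$.

\begin{claim}\label{cl:basic}
Let $V(\xi')$ and $W(\eta)$ range over tame families of functions supported in $[-20,20]^n$. Suppose that $V$ is even in $\xi_2-o$, where $o=0$ or $o=4$. Then the brackets $\{V,W\}$ form a cheap family.
\end{claim}

\begin{proof}
Choose $j_i$ such that $\kappa_i:=\beta^{j_i+l}/r_i\in[\Lambda,\Lambda^2)$. By Definition \ref{def:layout}, $1\leq j_i\leq3k$, and $\cJ_2:=\cI-l$ lies in $\{1,\dots,j_2-1\}$. Let $P\in\cA_k$ be the corresponding map of the first kind. Fix a cut-off $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$, and put
$$v(X,Y)=s_1\,V(\kappa_1X_1,\ o+\kappa_2X_2,\ \kappa_3X_3,\dots,\kappa_nX_n)\prod_i\chi(Y_i).$$
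This function is supported in $Q^n$ and is even in $X_2$. Its $C^r$ norm on $\cU$ is at most $\beta^{k/20}e^{o(k)}$. Let $\Theta$ be a $(k,r)$-small map which translates $x_2$ by $c_0+or_2$ on $\T\times[-\frac12,\frac12]^{2n-1}$, and set $\widetilde V=v\circ P^{-1}\circ\Theta^{-1}$. Then $\ell_{k,r}(\phi^\tau_{\widetilde V})\leq3$ for $|\tau|\leq1$ and $k$ large.

Denote by $B(\rho)$ the cube $[-\rho,\rho]^{2n}$ in the coordinates $(\xi',\eta)$. By Lemma \ref{lem:plane} and the evenness of $v$, we have $\widetilde V\circ\iota_c=s_1V$ on $B(100)$ for every centre $c$. Moreover, every point of $\supp\widetilde V$ with all $|Y_i|\leq1$ has all $|\xi_i'|\leq20$ relative to some centre, and in particular all $|X_i|\leq1$.

Define $\widetilde W$ in the same way, using the $s_i$ in place of the $r_i$, a map of the second kind, and no translation. No evenness is needed here, since there is no folding. Then $\widetilde W\circ\iota_c=s_1W$ on $B(100)$. The support of $\widetilde W$ lies in $\{|Y_i|\leq1\ \forall i\}$, and its points with all $|X_i|\leq1$ have all $|\eta_i|\leq20$. Therefore
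\begin{equation}\label{eq:supports}
\supp\widetilde V\cap\supp\widetilde W\subset\bigcup_c\iota_c(B(20)).
\end{equation}

Let $w(u)$ and $\widetilde w(u)$ be the commutator word of Lemma \ref{lem:product} in the flows of $V,W$ and of $\widetilde V,\widetilde W$ respectively, with $|u|\leq e^{-\varepsilon k/2}$. Follow a point through the successive flows which make up $\widetilde w(u)$. If its path avoids the intersection of the two supports, then it is moved by at most one of the two flows. It returns to its initial position, because the coefficients add up to zero. The same holds for $w(u)$, whose supports meet inside $B(20)$.

On the other hand, a path which meets $\iota_c(B(20))$ stays in $\iota_c(B(100))$, since its length in the coordinates $(\xi',\eta)$ is at most $|u|e^{o(k)}$. There the two pairs of flows coincide. By \eqref{eq:supports}, $\widetilde w(u)$ is therefore exactly $\iota_cw(u)\iota_c^{-1}$ on each $\iota_c(B(100))$, and is the identity elsewhere.

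We have $\ell_{k,r}(\widetilde w(u))\leq6C_\varrho$. The isotopy $w(u)$ is compactly supported in a cube, so it has a compactly supported Hamiltonian. The proof now ends as for Claim \ref{cl:closure}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fact}]
By admissibility, $F_k=\partial_{\eta_1}G$ with $G$ tame and supported in $\T\times[-1,1]^{2n-1}$. Use a tame partition of unity in $\xi_1$, with $k^C$ terms, and Claim \ref{cl:closure}. This reduces us to the case where $G$ is supported in the cube $B(1)$ attached to some $t_a$.

Choose $V_0(\xi')$ and $W_0(\eta)$ supported in $[-2,2]^n$, with $V_0$ even in $\xi_2$, and equal to $\frac12(r_1\xi_1')^2$ and $\eta_1$ near $[-1,1]^n$. Then $U=\{V_0,W_0\}$ is cheap by Claim \ref{cl:basic}. It is supported in $B(2)$ and equals $\xi_1-t_a$ near $B(1)$. Hence $\partial_{\eta_1}G=\{U,G\}$.

For $\mu,\mu'\in\Z^n$ put
$$V_\mu=e^{(1+i/2)\xi'_1+i\langle\mu,\xi'\rangle},\qquad W_{\mu'}=e^{\eta_1+i\langle\mu',\eta\rangle}.$$
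Then $\{V_\mu,W_{\mu'}\}=r_1^{-1}p_{\mu\mu'}V_\mu W_{\mu'}$, where
$$p_{\mu\mu'}=\big(1+i(\mu_1+\tfrac12)\big)(1+i\mu_1')-r_1\sum_{j\geq2}\hbar_j\mu_j\mu'_j .$$
The imaginary part of $p_{\mu\mu'}$ is $\mu_1+\mu_1'+\frac12$, so $|p_{\mu\mu'}|\geq\frac12$. Expand $Ge^{-(1+i/2)\xi_1'-\eta_1}$ in a Fourier series on $B(\pi)$. This writes $G$, on $B(\pi)$, as a series of the brackets $\{V_\mu,W_{\mu'}\}$.

Since $G$ is tame, the sum of the terms of frequency above $e^{\varepsilon k}$ is negligible for each fixed $\varepsilon>0$. By a diagonal argument the same is true with a threshold $e^{o(k)}$. Taking real parts, we find that on $B(\pi)$ the function $G$ is a negligible term plus $e^{o(k)}$ brackets $\{V,W\}$ of tame real functions $V(\xi')$, $W(\eta)$.

Cut each $V$ and $W$ off between $[-2,2]^n$ and $[-3,3]^n$, and add to $V$ its reflection in $\{\xi_2=4\}$. Nothing changes on $B(2)$, and Claim \ref{cl:basic} now applies. Thus $\{U,G\}$ is a negligible term plus $e^{o(k)}$ terms $\{U,\{V,W\}\}$. It is cheap by Claim \ref{cl:closure}.
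\end{proof}

\section{A hypersurface with one closed characteristic}\label{sec:plug}

Let $\cN=T^*\T^2\times\R^{2n-4}$, with coordinates $(t,E,\theta,I,w)$, where $E$ and $I$ are the momenta of $t$ and $\theta$. Near $\theta=0$ we write $z=(\theta,I,w)\in\R^{2n-2}$. Let $O$ be the circle $\{E=0,z=0\}$, and let $T:\cN\to\cN$ be the translation $\theta\mapsto\theta+\beta$.

\subsection{The half-plug}
Choose a non-decreasing function $\psi$, with $\psi(u)=u$ near $0$ and $\psi(u)=1$ for $u\geq1/100$. Put
$$H(s,p,z)=p\,\psi(s^2+p^2+|z|^2).$$
Then $\partial_pH>0$ except at the origin. Let $p=\hat p(s,E,z)$ be the solution of $H=E$, and define
$$h(E,z)=\int_\R\big(\hat p(s,E,z)-E\big)\,ds .$$
This function is smooth on $\cN\setminus O$ and has compact support. It is odd in $E$ and depends only on $E$ and $|z|^2$. Any two functions of $E$ and $|z|^2$ Poisson commute. Let $\Phi$ be the time-one map of $h$, extended by the identity on $O$. It is a discontinuous bijection of $\cN$.

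\begin{lemma}\label{lem:scaling}
As $\sigma\to0$, the functions $\sigma^{-2}h(\sigma^3E,\sigma z)$ are bounded in $C^\infty$ on compact subsets of $\{(E,z)\neq0\}$.
\end{lemma}

\begin{proof}
For $|s|\leq c$ and $(E,z)$ near $0$, where $c$ is small, $\hat p$ is the root $p_0$ of $p(s^2+p^2+|z|^2)=E$. So $h-\int_{-c}^cp_0\,ds$ is smooth near $0$. It is odd in $E$, hence $O(\sigma^3)$ after the substitution. By homogeneity, the remaining term contributes $\int_{-c/\sigma}^{c/\sigma}p_0(s,E,z)\,ds$. Finally, $p_0$ and its derivatives in $(E,z)$ are $O(s^{-2})$, because $s^2p_0$ is a smooth function of $(s^{-2},E,z)$ for large $|s|$.
\end{proof}

\subsection{Cancelling the holonomy}
The following is the key step.

\begin{proposition}\label{prop:core}
There is a compactly supported Hamiltonian diffeomorphism $G$ of $\cN$ such that $TG\Phi$ has no periodic point.
\end{proposition}

\begin{proof}
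The construction proceeds in stages $b\geq b_1$, where $b_1$ is a large constant.

\medskip\noindent\emph{Step 1: towers and slots.}
Let $Z_b=\{\|\theta\|<\beta^b/4\}$. By Lemma \ref{lem:dioph}, the sets $T^\nu Z_b$ with $|\nu|\leq q_{b+1}/3$ are pairwise disjoint. By \eqref{eq:address}, for an address $d$ of length $b$ and $m<b$,
\begin{equation}\label{eq:nested}
T^{\nu(d)}Z_b\subset T^{\nu(d_1,\dots,d_m)}Z_m .
\end{equation}
Let $\nu_b=10(q_1+\dots+q_b)$. Stage $b$ has two disjoint towers. The \emph{first} consists of the $T^\nu Z_b$ with $-q_b\leq\nu\leq2q_b$, and has base $Z_b$. The \emph{second} consists of those with $\nu_b\leq\nu\leq12q_b$, and has base $T^{\nu_b}Z_b$.

Put $D=\{20,21,\dots,20+2d_0\}$ and $a=\lfloor b/10\rfloor$. The \emph{slots} of stage $b$ are the sets $T^{\nu(d)}Z_b$ whose address satisfies
$$d_1=\dots=d_a=10,\quad d_{a+1},\dots,d_{b-4}\in D,\quad d_{b-3}=d_{b-2}=d_{b-1}=20,\quad d_b\in\{-1,0,1,11\}.$$
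There are $N_b=|D|^{b-4-a}$ slots for each last digit. Those with last digit $11$ are floors of the second tower, and the others are floors of the first. None of them is a base.

For $m<b$, \eqref{eq:nested} shows that a slot of stage $b$ lies in the base of the second tower of stage $m$ if $m\leq a$. If $m>a$ it misses both towers of stage $m$, since $d_m\geq20$. In particular, all the slots are pairwise disjoint. To \emph{place} a map $g$ supported in $Z_b$ in the slot $T^\nu Z_b$ means to form $T^\nu gT^{-\nu}$.

\medskip\noindent\emph{Step 2: the first tower.}
Let $L$ be the linear map $(\theta,I)\mapsto(\beta^{1/3}\theta,\beta^{-1/3}I)$, and put $\sigma_b=\beta^{b_1+2b/3}$. Fix a cut-off $\chi(E,|z|^2)$, even in $E$, equal to $1$ near $0$ and supported in $\{|E|\leq1,|z|\leq1\}$. Set
$$\chi_b=\chi(E/\sigma_b^3,|z|^2/\sigma_b^2),\qquad h_b=(\chi_bh)\circ L^{b_1-b}.$$
Let $\Phi_b$ be the time-one map of $h_b$, extended by the identity on $O$. It is supported in the box
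$$\Delta_b:\quad |E|\leq\sigma_b^3,\quad|\theta|\leq\beta^{b+2b_1/3},\quad|I|\leq\beta^{b/3+4b_1/3},\quad|w_i|\leq\sigma_b .$$
We define two smooth maps supported in $Z_b$. Each is the time-one map of a function of the form $s_1F$, where $s_1$ is a unit chosen for $E$, and the \emph{profile} $F$ is an admissible function of $t$ and of the remaining coordinates divided by their units.

For the first map $g_b$, take $\sigma_b^2$ as the unit for $E$, and $2\Lambda$ times the half-widths of $\Delta_b$ as the units for $z$. Multiply $\frac13\theta I\log\beta$ by a fixed cut-off in the rescaled coordinates, and subtract the translate by $\sigma_b^2/2$ in $E$. We take the cut-off supported in $|E|\leq\sigma_b^2/5$, and equal to $1$ where $|E|\leq\sigma_b^2/10$ and the rescaled $z$-coordinates are at most $\frac12$ in absolute value. The profile does not depend on $b$, and $g_b=L$ on $\Delta_b$.

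The second map $f_b$ is the time-one map of
$$N_b^{-1}(h_{b+1}-h_b\circ L^{-1})=N_b^{-1}\big((\chi_{b+1}-\chi_b)h\big)\circ L^{b_1-b-1},$$
and the units are the half-widths of $L\Delta_b$. The profile is admissible because it is odd in $E$. By Lemma \ref{lem:scaling}, its $C^r$ norm is $O(1/(\sigma_bN_b))$. This is bounded in $b$, since $|D|^{9/10}>\Lambda^{2/3}$. The functions $h_{b+1}$ and $h_b\circ L^{-1}$ commute, so
\begin{equation}\label{eq:step}
f_b^{N_b}\,g_b\,\Phi_b\,g_b^{-1}=\Phi_{b+1}.
\end{equation}
We place $g_b^{-1}$ in one slot with last digit $-1$, we place $g_b$ in one slot with last digit $0$, and we place $f_b$ in every slot with last digit $1$.

\medskip\noindent\emph{Step 3: the second tower.}
Let $\theta_*=\sum_{i\geq1}10\beta^i$ and $\rho_b=\beta^{b+1}/4$. Identify $\cU$ with a subset $\cU_b$ of the base $T^{\nu_b}Z_b$ by the conformally symplectic map
$$t=x_1,\qquad E=\rho_b^2y_1,\qquad(\theta-\theta_*,I,w)=\rho_b(x_2,y_2,\dots,x_n,y_n).$$
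Using powers of $T$, we can then place compactly supported maps of $\cU$ in the floors of the second tower.

Form a list as follows. For every $P\in\cA_k$ with $k\leq b^2$, write the letters of $P^{-1}$ in the order in which they act, then a \emph{blank}, then the letters of $P$. Pad the list with identities so that its length is $|D|^{e}$, where $e=O(\log b)$. We call this list the \emph{period}. Repeat it along the slots with last digit $11$, in the order of increasing $\nu$, and place the letters accordingly. If $b_1$ is large, there are at least $2^b$ periods. The position of a slot in its period is determined by the digits $d_{a+1},\dots,d_{a+e}$.

If the blanks of a period are left empty, the ordered product of its letters is the identity. If one blank is filled with $v$, the product is $PvP^{-1}$.

Let $\Psi_b$ be the product of all the maps placed at stage $b$ in Steps 2 and 3.

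\medskip\noindent\emph{Step 4: filling the blanks.}
Let $b$ be large and $b_1\leq m\leq b/100$, and view $\Psi_b$ in the chart $\cU_m$. We claim that it is a product of at most $b^C$ maps $\phi^1_{F^\sharp}$, with layouts of order $b$ and admissible $F$ satisfying $\|F\|_{C^r}\leq b^{C_r}$ for all $r$.

We take one factor for each of $g_b^{\pm1}$, one for all the copies of $f_b$ together, and one for each position in the period. For a given factor, the digits $d_i$ run freely through $D$ for $i$ in an interval, which is $\emptyset$, $(a,b-4]$ or $(a+e,b-4]$ respectively. The other digits are fixed. Since $\beta^i/\rho_m=4\beta^{i-m-1}$, the centres have the required form, with $\cI$ equal to this interval shifted by $-m-1$.

The supports lie within $\beta^a$ of $\theta_*$ in the coordinate $\theta$, so $|c_0|\leq4\beta^{a-m-1}\leq\beta^{b/20}$. Every unit for $\theta$ is at most $\beta^b/4$, so $r_2\leq\beta^{b-m-1}\leq\beta^{i+4}$ for $i\in\cI$. All units lie between $\sigma_b^3$ and $\beta^{b/3}$. After division by $\rho_m$ or $\rho_m^2$, they therefore lie in $[\beta^{3b},\beta^{b/20}]$. Lastly $s_1\leq r_is_i$: the unit for $E$ is $\sigma_b^2$, $\sigma_b^3$ or $\rho_b^2$, and the corresponding areas in the other planes are $4\Lambda^2\sigma_b^2$, $\sigma_b^2$ and $\rho_b^2$. This proves the claim.

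The bound of Proposition \ref{prop:fact} is uniform over all such layouts and profiles, since otherwise there would be a sequence violating it. By a diagonal argument, there are $r(b)\to\infty$ and $\varepsilon(b)\to0$ such that
$$\ell_{b,r(b)}(\Psi_b)\leq e^{\varepsilon(b)b}\quad\text{in the chart }\cU_m,\text{ whenever }b_1\leq m\leq b/100 .$$
Put $m(b)=\lceil\max(\sqrt b,\,10\,\varepsilon(b)b)\rceil$. Choose $b_0>b_1$ so large that all of the above holds, and $b_1\leq m(b)\leq b/100$, for $b\geq b_0$. For $m\geq b_1$ define
$$\Pi_m=\prod_{b\geq b_0,\ m(b)=m}\Psi_b .$$
Only indices $b\leq m^2$ occur. So in the chart $\cU_m$, the map $\Pi_m$ is a product of at most $m^2e^{m/10}<2^m$ factors $PvP^{-1}$, with $P\in\cA_b$ and $v$ $(b,r(b))$-small for one of these $b$.

Place the $v$ of the $i$-th factor to act in the appropriate blank of the $i$-th period of stage $m$. Let $\Upsilon_m$ be the product of the maps so placed. By construction, the ordered product of everything placed in the second tower of stage $m$, brought back to the base, is $\Pi_m$.

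Fix $r$. We have $b/m(b)\to\infty$ and $r(b)\to\infty$. So for large $m$, the Hamiltonian of each $v$ placed at stage $m$ has $C^r$ norm on $\cN$ at most
\begin{equation}\label{eq:smooth}
C_r\,\rho_m^{-2r}\beta^{b/40}\leq\beta^m .
\end{equation}
These Hamiltonians have disjoint supports. Their sum over all stages therefore converges in $C^\infty$, and it generates $\prod_m\Upsilon_m$. We define
$$G=\prod_{b_1\leq b<b_0}\Psi_b\ \circ\prod_{m\geq b_1}\Upsilon_m\ \circ\ \phi^1_{(\chi_{b_1}-1)h}.$$
This is a smooth, compactly supported Hamiltonian diffeomorphism. Note that it involves only finitely many of the $\Psi_b$.

\medskip\noindent\emph{Step 5: there are no periodic points.}
For $m\geq b_1$, let $\mathcal B_m$ be the set of $b\geq m$ such that $b<b_0$ or $m(b)<m$. It contains $m$. Put
$$F_m=T\circ\Phi_m\circ\prod_{b\in\mathcal B_m}\Psi_b\circ\prod_{j\geq m}\Upsilon_j .$$
The factors after $T$ have disjoint supports, and $F_{b_1}=TG\Phi$.

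Collapse the two towers of stage $m$, using Lemma \ref{lem:tower}. By Step 1, the later stages meet these towers only in the base of the second one. Collapsing the first tower replaces its contents by $\Phi_{m+1}$, by \eqref{eq:step}. Collapsing the second removes the remaining maps of stage $m$ and inserts $\Pi_m$ in its base. The result is $F_{m+1}$. Hence all the $F_m$ are conjugate to $TG\Phi$.

Now $T^{-1}F_m$ changes $\theta$ by less than $\beta^m$, because it moves points only within $Z_m$ or within slots of stage at least $m$. If $TG\Phi$ had a point of period $N$, so would every $F_m$. We would get $\|N\beta\|\leq N\beta^m$ for all $m$, which is impossible since $\beta$ is irrational.
\end{proof}

\subsection{The hypersurface}
We now work in $T^*\T\times\cN=T^*\T^3\times\R^{2n-4}$, with additional coordinates $(s,S)$. Let $\Sigma_0=\{S+\beta I=0\}$. Its characteristic flow is the suspension of $T$.

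\begin{proposition}\label{prop:model}
There are a hypersurface $\Sigma$, equal to $\Sigma_0$ outside a compact set, and a constant $C$, such that:
\begin{enumerate}
\item $\Sigma$ has exactly one closed characteristic. It is a circle along which only $t$ varies, and some other characteristic is asymptotic to it.
\item Let $\tau=\kappa s+\kappa'\theta+\kappa''t$, with $\kappa''>0$ and $\kappa>C(|\kappa'|+\kappa'')$. Then every line of direction $d\tau$ in a cotangent fibre meets $\Sigma$ exactly once, transversally.
\end{enumerate}
\end{proposition}

\begin{proof}
For $|s|<\frac12$, use the symplectic coordinates $\theta'=\theta-\beta s$, $S'=S+\beta I$, and write $z'=(\theta',I,w)$. Let $K$ be a compactly supported Hamiltonian which generates $G$ during the time interval $s\in[\frac15,\frac25]$. Define $\Sigma=\{\mathcal H=0\}$, where
$$\mathcal H=S'+(H-p)(s,S'-E,z')+K(s,t,E,z').$$
In the half-plug $|s|\leq\frac1{10}$, this reads $\mathcal H=E+H(s,S'-E,z')$. If $|S'-E|\leq\frac1{10}$ at a point of $\Sigma$ in the half-plug, then $|E|\leq\frac1{10}$. So $\Sigma=\Sigma_0$ outside a compact set.

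In the half-plug, $\dot s=\partial_pH$ and $\dot t=1-\dot s$. Elsewhere $\dot s=1$. Thus $\dot s>0$ on $\Sigma$, except along the circle $s=S'=E=0$, $z'=0$. This circle is a closed characteristic, and the characteristics which enter the half-plug through $O$ converge to it.

Where $(E,z')\neq0$, the half-plug is given by $S'+\hat p(s,E,z')-E=0$. The functions $\hat p(s,\cdot)-E$ commute with each other, so its holonomy is $\Phi$. The return map to $\{s=-\frac12\}$ is therefore $TG\Phi$, on the complement of $O$. Any other closed characteristic would give a periodic point of this map. This proves (1).

Near the origin, $|\partial_IH|=2|p||I|\leq\partial_pH$. By compactness, $|\dot\theta|\leq C\dot s$ on all of $\Sigma$, and $|\dot t|\leq C$. If $C$ is large, it follows that $\dot\tau=\kappa\dot s+\kappa'\dot\theta+\kappa''\dot t>0$ on $\Sigma$. This is the derivative of $\mathcal H$ along the lines in (2). On each such line, $\mathcal H$ runs from $-\infty$ to $+\infty$, because $\mathcal H-S'$ is bounded. This proves (2).
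\end{proof}

\begin{lemma}\label{lem:approx}
The hypersurface $\Sigma$ can be chosen to be a $C^\infty$ limit of hypersurfaces $\Sigma^\delta$, $\delta\to0$, with the following property. There are diffeomorphisms $\Xi^\delta:\Sigma_0\to\Sigma^\delta$ which preserve the restrictions of the symplectic form and equal the identity outside a fixed compact set.
\end{lemma}

\begin{proof}
Replace $|z|^2$ by $|z|^2+\delta^2$ in $H$, $h$ and $\chi_b$. For $\delta>0$ we have $\dot s>0$ everywhere, the holonomy $\Phi^\delta$ is smooth, and $\Phi_b^\delta=\Id$ for all $b\geq b(\delta)$. We may assume $b(\delta)\geq b_0$. Lemma \ref{lem:scaling} holds with one more $z$-variable, so the profiles of the $f_b^\delta$ are bounded uniformly in $\delta$. Hence we can choose $r(b)$, $\varepsilon(b)$ and $b_0$ independently of $\delta\geq0$.

Repeat the construction, omitting all stages $b\geq b(\delta)$. Step 5 now ends with $F^\delta_{b(\delta)}=T$. So $TG^\delta\Phi^\delta$ is conjugate to $T$ by a Hamiltonian diffeomorphism supported in a fixed compact set. Transporting this conjugacy along the characteristics gives $\Xi^\delta$.

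It remains to arrange that $K^\delta\to K$. For fixed $m$, the map $\Pi_m^\delta\Pi_m^{-1}$ is generated by a Hamiltonian which tends to $0$ in $C^\infty$. As soon as its $C^m$ norm on $\cN$ is below $\beta^m$, we factor $\Pi_m^\delta$ by using the chosen factorization of $\Pi_m$ and this one additional factor, with $P=\Id$. Then the Hamiltonian of each stage converges as $\delta\to0$, and \eqref{eq:smooth} bounds the tails uniformly.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Hamiltonian diffeomorphisms}
\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $\dim M=2n$. Fix an integer $\kappa>C(1+\max p_i)$, with $C$ as in Proposition \ref{prop:model}, and put $\alpha=1/(\kappa+\beta)$. For $p\in\{p_1,\dots,p_j\}$, use on $\T^3$ the coordinates
$$\tau=\kappa s+\theta+pt,\qquad u=s,\qquad t .$$
Their momenta $(\mathcal T,U,E')$ satisfy $S+\beta I=(\kappa+\beta)\mathcal T+U$. By Proposition \ref{prop:model}(2),
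$$\Sigma=\{\mathcal T+\alpha U+K^{(p)}_\tau(u,U,t,E',w)=0\},$$
where $K^{(p)}$ has compact support and is $1$-periodic in $\tau$. The characteristics of $\Sigma$ are the trajectories of the Hamiltonian $\alpha U+K^{(p)}_\tau$. The closed one winds $p$ times around the $\tau$-circle. So the time-one map has exactly one periodic orbit, of minimal period $p$. It also has a non-periodic point whose forward orbit converges to that orbit.

The conformally symplectic scaling $(U,E',w)\mapsto(\epsilon^2U,\epsilon^2E',\epsilon w)$ commutes with the flow of $U$. Using it, we may assume that $K^{(p)}$ is supported as close to the zero section as we like.

A neighbourhood of a free orbit of $R$ is equivariantly symplectomorphic to $\T\times(-\epsilon,\epsilon)\times B^{2n-2}$, with moment map $U$ up to a constant. A thin neighbourhood of the zero section of $T^*\T\times\R^{2n-4}$ embeds symplectically in the ball $B^{2n-2}$. We can therefore transplant $K^{(p_1)},\dots,K^{(p_j)}$ to disjoint invariant open subsets of $M$. Add them to $\alpha$ times the moment map, and let $\varphi$ be the time-one map. Outside these subsets $\varphi=R_\alpha$, whose only periodic points are the fixed points of the action. This proves (1). Item (3) holds because $\varphi$ has a non-recurrent point.

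For small $\delta$, the hypersurface $\Sigma^\delta$ of Lemma \ref{lem:approx} is also a graph. It defines a diffeomorphism $\varphi^\delta$, and $\varphi^\delta\to\varphi$ in $C^\infty$. The circle-valued function $\tau\circ\Xi^\delta-\tau$ vanishes outside a compact subset of $\Sigma_0=\T^3\times\R^{2n-2}$. Since $n\geq2$, it lifts to a compactly supported real function. Both $\tau$ and $\tau\circ\Xi^\delta$ have positive derivative along the characteristics. After a reparametrization along the characteristics, we may therefore assume $\tau\circ\Xi^\delta=\tau$.

The restriction of $\Xi^\delta$ to $\{\tau=0\}$ is then a symplectic conjugacy between the rotation by $\alpha$ and the time-one map defined by $\Sigma^\delta$. Its support lies in a fixed compact set, so it can be transplanted to $M$ as well. This proves (2).
\end{proof}

\subsection{Reeb flows}
We use twice the fact that every non-empty open convex cone in $\R^k$ contains a basis of $\Z^k$. Indeed, take a basis with $e_1$ in the cone, and replace $e_i$ by $e_i+Ne_1$ for $i\geq2$, with $N$ large.

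\begin{proof}[Proof of Theorem \ref{theo:contact}]
Let $\dim Y=2n+1$. We first make $\Sigma$ into a $C^3$-small perturbation of a hyperplane.

The companion matrix of $x^3-x-1$ lies in $SL(3,\Z)$. It has one real eigenvalue $\vartheta>1$ and two complex eigenvalues of modulus $\vartheta^{-1/2}$. By the fact above, it has a conjugate $\mathsf A\in SL(3,\Z)$ whose expanding left eigenvector $\tau$ satisfies the conditions of Proposition \ref{prop:model}(2). Complete $\tau$ to linear coordinates $(\tau,x)\in\R\times\C$ which diagonalize $\mathsf A$, and let $(\mathcal T,y)$ be their momenta. Then
$$\Sigma=\{\mathcal T+\ell(y)+K(\tau,x,y,w)=0\},$$
where $\ell$ is linear, and $K$ has bounded derivatives and bounded support in $(y,w)$.

Apply the cotangent lift of $\mathsf A^j$. Then multiply all momenta by $\vartheta^{-j}$, and $w$ by $\vartheta^{-j/2}$. This map is conformally symplectic. Up to rotations of the variables $x$ and $y$, the image $\Sigma_j$ of $\Sigma$ is
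$$\mathcal T+\vartheta^{-3j/2}\ell(y)+\vartheta^{-2j}K(\vartheta^{-j}\tau,\ \vartheta^{j/2}x,\ \vartheta^{j/2}y,\ \vartheta^{j/2}w)=0 .$$
The last term tends to $0$ in $C^3$, and its support in $(y,w)$ shrinks to the origin. Thus $\Sigma_j$ is a $C^3$-small perturbation of the hyperplane annihilating a vector $v_j\in\R^3$, and $v_j\to v_\infty\neq0$. Moreover $v_j$ is a multiple of $e_j+\beta e_j'$, where $e_j,e_j'$ are the first two columns of $\mathsf A^j$. After passing to a subsequence, the planes $\operatorname{span}(e_j,e'_j)$ converge to a plane $\Pi$. We regard $\R^3$ as a subspace of the Lie algebra $\R^k$ of the torus.

Let $\mu$ be the homogeneous moment map on the symplectization of $Y$, and let $v_0\in\R^k$ generate the Reeb flow. For $v$ near $v_0$, the hypersurface $Y_v=\{\langle v,\mu\rangle=1\}$ is $C^\infty$-close to $Y=Y_{v_0}$, and its characteristic flow is generated by $v$. There are finitely many isotropy algebras $\mathfrak h\subset\R^k$, and none of them is all of $\R^k$.

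We claim that there is $B\in GL(k,\Z)$ such that the direction of $Bv_\infty$ is as close as we like to that of $v_0$, and such that $B\Pi\cap\mathfrak h=0$ for every $\mathfrak h$ of codimension at least $2$. Take $B=B_0B_1B_2$. Here $B_2$ changes signs so as to make the coordinates of $v_\infty$ non-negative, and the columns of $B_0$ lie in a thin convex cone around $v_0$. The first condition holds for every $B_1$ in the semigroup generated by the elementary matrices $\Id+E_{ii'}$, $i\neq i'$. This semigroup is Zariski dense in $SL(k,\R)$, and the second condition is non-empty and Zariski open. The claim follows.

Take $j$ large, and let $v$ be a positive multiple of $Bv_j$ close to $v_0$. If $\mathfrak h$ has codimension at least $2$, then $Be_j$ and $Be'_j$ project to independent rational vectors in $\R^k/\mathfrak h$. So $v$ projects to an irrational direction. The closed characteristics of $Y_v$ are therefore exactly the $N_0$ one-dimensional orbits of the torus.

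Near a free orbit, the symplectization is equivariantly an open subset of $T^*\T^k\times\R^{2n+2-2k}$, with $\mu$ given by the momenta. Change coordinates by $B$ and restrict to a Darboux ball in the factor $T^*\T^{k-3}$. We obtain an open subset of $T^*\T^3\times\R^{2n-4}$, independent of $j$, in which $Y_v$ is a translate of the hyperplane annihilating $v_j$.

In this subset choose $N-N_0$ disjoint pieces of $Y_v$ of the form $\T^3\times(\text{ball})$, and replace each by the corresponding piece of a translate of $\Sigma_j$. For large $j$, each piece contains the entire perturbation. It is invariant under the characteristic flow, and carries exactly one closed characteristic. The new hypersurface is $C^3$-close to $Y$, so it is the graph of a smooth function $f$ which is $C^3$-close to $1$. Its closed characteristics are the closed Reeb orbits of $f\lambda$, and there are $N$ of them.
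\end{proof}

\subsection{The exponentially Liouville case}
We use the inequality of \cite[Theorem 1]{JS}: there is a constant $C$ such that, for all $\varphi\in\Ham(M,\omega)$,
\begin{equation}\label{eq:JS}
d_{C^0}(\varphi,\Id)\leq C\sqrt{\gamma(\varphi)}\,\|D\varphi\| .
\end{equation}
We combine it with a version of Weinstein's averaging of almost invariant submanifolds \cite{We}.

\begin{proof}[Proof of Theorem \ref{theo:liouville}]
Choose a sequence $q\to\infty$ along which $\gamma(\varphi^q)$ is $O(e^{-cq})$ for every $c$. Call a quantity with this property \emph{tiny}; for maps, we require it in every $C^r$ norm. Each $C^r$ norm of $\varphi^j$, $|j|\leq q$, is at most $e^{O(q)}$. By \eqref{eq:JS} and interpolation, the distance from $\varphi^q$ to the identity is tiny.

Embed $M$ in $\R^d$, and define
$$\iota:M\to\R^{dq},\qquad\iota(x)=(x,\varphi(x),\dots,\varphi^{q-1}(x)).$$
Let $\mathsf S$ be the cyclic shift of the $q$ factors. Then $\mathsf S^j\iota-\iota\varphi^j$ is tiny, uniformly for $0\leq j<q$. Since $\iota(M)$ is a graph over $M$, it has a tubular neighbourhood of radius $e^{-O(q)}$ on which the nearest-point projection $\pi$ has derivatives of size $e^{O(q)}$. The map $\mathsf S^{-j}\pi\mathsf S^j$ is the nearest-point projection to a tiny perturbation of $\iota(M)$. So the average $\bar\pi$ of these maps commutes with $\mathsf S$, and $\bar\pi-\pi$ is tiny.

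Within distance $e^{-O(q)}$ of $\iota(M)$, the eigenvalues of $D\bar\pi(y)$ cluster near $0$ and $1$. Let $\Pi_y$ be the spectral projection for the cluster near $0$. The equation
$$\Pi_y(y-\bar\pi(y))=0$$
is invariant under $\mathsf S$. It is equivalent to its orthogonal projection to the normal space at $\pi(y)$. The left side of the projected equation is tiny along $\iota(M)$, and its derivative along the normal fibres is close to the identity. By the implicit function theorem, the solutions form the image of an embedding $\iota'$ with $\iota'-\iota$ tiny, and this image is invariant under $\mathsf S$.

Hence $g=\iota'^{-1}\mathsf S\iota'$ satisfies $g^q=\Id$, and the distance from $g^j$ to $\varphi^j$ is tiny for $0\leq j<q$. The average of the forms $(g^j)^*\omega$ is $g$-invariant, is cohomologous to $\omega$, and differs from $\omega$ by a tiny form. By Moser's theorem, a tiny conjugation makes $g$ symplectic. Its flux is then represented by a tiny class, $q$ times which lies in the flux group. That group is discrete \cite{On}, so $g$ is Hamiltonian. This proves the first assertion.

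Let $x$ be a fixed point of $\varphi$. Then $\iota(x)$ is fixed by $\mathsf S$, and so is the unique nearest point of $\iota'(M)$. Thus $g$ has a fixed point $x'$ at a tiny distance from $x$, and the eigenvalues of $Dg(x')$ are $q$-th roots of unity. In particular, the eigenvalues of $D\varphi(x)$ have modulus $1$.

Suppose that $x$ is degenerate. Then $\det(Dg(x')-\Id)$ is tiny. A $q$-th root of unity other than $1$ is at distance at least $1/q$ from $1$, so $Dg(x')$ has the eigenvalue $1$. Since $g$ has finite order, the component of its fixed set through $x'$ is a closed symplectic submanifold of positive dimension. By Stokes' theorem, it is not contained in any small ball centred at $x$, so it meets the boundary of the ball. Letting $q\to\infty$, we find a fixed point of $\varphi$ on the boundary of every small ball centred at $x$. Hence $x$ is not isolated.

Finally, let $\varphi$ be a pseudo-rotation. Every iterate $\varphi^m$ is super-exponentially $\gamma$ rigid, because $\gamma(\varphi^{mq})\leq m\gamma(\varphi^q)$. By the above, all fixed points of $\varphi^m$ are non-degenerate, with eigenvalues on the unit circle. So each has index $+1$. The Lefschetz formula shows that $\varphi^m$ has exactly $\chi(M)$ fixed points for every $m\geq1$, and the last assertion follows.
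\end{proof}

\end{document}
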